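# Nonlinear stability and instability of relativistic star clusters

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider static, compactly supported solutions of the spherically symmetric Einstein–Vlasov system that are decreasing functions of the particle energy. We prove that positivity of the second variation of the mass, under the Casimir constraints, implies nonlinear stability. Nearby solutions exist for all time, are causally geodesically complete, and stay close to the equilibrium. The equilibrium need not be small. We also prove that linear instability implies nonlinear instability. In particular, relativistic polytropes are nonlinearly stable up to the first critical point of the binding energy, and the King model is nonlinearly stable at small central redshift and nonlinearly unstable at large central redshift. The main new tool is a bound on particle momenta that is uniform in time.

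## 1. Introduction and results

### 1.1 What was known

Lemou, Méhats and Raphaël [15] proved that a Newtonian galaxy $F(E,L)$ with $\partial_EF<0$ is nonlinearly stable under spherical perturbations. For isotropic models they later removed the symmetry assumption [16].

In general relativity the answer should depend on how relativistic the cluster is. The work of Zel'dovich and Podurets [22], Ipser and Thorne [14] and Ipser [13] predicts stability up to the first maximum of the binding energy, and instability at large central redshift. The rigorous results so far are linear.

- Hadžić and Rein [12] proved linear stability at small redshift.
- Hadžić, Lin and Rein [11] proved linear instability at large redshift. They also showed that a cluster is spectrally stable if the corresponding fluid star is. The fluid case is decided by the turning point principle of Hadžić and Lin [10].
- Günther, Rein and Straub [7] characterized linear stability by a Birman–Schwinger principle.

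Nonlinear stability at small redshift and nonlinear instability at large redshift are both posed as open problems in [11]. To our knowledge, no non-vacuum static solution was known to be nonlinearly stable; see [2, 19].

The obstruction is that the conserved mass is supercritical, so even global existence near an equilibrium was unknown. Global existence was known for special data, such as small [20] or outgoing [3] data, and for solutions whose matter avoids the centre [1]. Recently Eo [5] controlled a small amount of bound matter around a black hole on long finite time intervals.

We solve both problems in spherical symmetry.

### 1.2 The equations

The metric is $-e^{2\mu}dt^2+e^{2\lambda}dr^2+r^2d\Omega^2$. For $x,v\in\mathbb R^3$ put
$$r=|x|,\quad w=\frac{x\cdot v}{r},\quad L=|x\times v|^2,\quad \langle v\rangle=\sqrt{1+|v|^2},\quad u=\frac w{\langle v\rangle}.$$
All functions of $(x,v)$ are spherically symmetric. They are thus functions of $(r,w,L)$, and $dx\,dv=4\pi^2dr\,dw\,dL$. The Einstein–Vlasov system is
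$$\partial_tf+e^{\mu-\lambda}\frac v{\langle v\rangle}\cdot\partial_xf-\big(\lambda_tw+e^{\mu-\lambda}\mu'\langle v\rangle\big)\frac xr\cdot\partial_vf=0,\tag{1.1}$$
$$e^{-2\lambda}=1-\frac{2m}r,\qquad \mu'=e^{2\lambda}\Big(\frac m{r^2}+4\pi rp\Big),\qquad \mu(t,\infty)=0,\tag{1.2}$$
where $m=4\pi\int_0^rs^2\rho\,ds$ and
$$(\rho,\,J,\,p,\,p_T)=\int\Big(\langle v\rangle,\ w,\ \frac{w^2}{\langle v\rangle},\ \frac{L}{2r^2\langle v\rangle}\Big)f\,dv .$$

A datum $\mathring f$ is *admissible* if $0\le\mathring f\in C^1_c$ and $2m<r$ for $r>0$. We use the following facts from [20]; see also [1, 19].

An admissible datum launches a unique local solution, with $f,\lambda,\mu,\lambda_t,\lambda',\mu'$ of class $C^1$. It can be continued as long as $|v|$ stays bounded on the support of $f$. It satisfies the remaining Einstein equations, namely $\lambda_t=-4\pi re^{\mu+\lambda}J$ and
$$(e^{\mu-\lambda}\mu')'-\partial_t(e^{\lambda-\mu}\lambda_t)=e^{\mu+\lambda}\mathcal K,\qquad \mathcal K=4\pi(\rho-p)+8\pi p_T-\frac{2m}{r^3}.\tag{1.3}$$
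The ADM mass $M=m(t,\infty)$ is conserved. The characteristic flow preserves $f$, $L$ and the measure $e^\lambda dx\,dv$.

### 1.3 Equilibria

Let $Q\not\equiv0$ be a static solution. Its quantities carry the index $0$. Put
$$E=e^{\mu_0}\langle v\rangle,\qquad \psi=e^{\mu_0+\lambda_0},\qquad dz=e^{\lambda_0}dx\,dv.$$
We assume the following analogue of the hypothesis of [15].

**(A)** $Q=F(E,L)$, where $F\ge0$ is continuous on $(0,\infty)\times[0,\infty)$ and vanishes for $E\ge E_0$, with $E_0<1$. On $\{F>0\}$ the derivative $F'=\partial_EF$ exists and is continuous and negative. For $L$ in any bounded set, $|F'(s,L)|\le\omega(s)$ for some $\omega\in L^1_{\rm loc}$.

Let $\Omega=\{Q>0,\ L>0\}$. We write $|F'|$ for $|F'(E,L)|$, extended by zero outside $\Omega$. Let $H$ be the Hilbert space of functions that vanish outside $\Omega$ and have finite norm $\|h\|^2=\int_\Omega h^2|F'|^{-1}dz$. For $h\in H$ define
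$$m_h(r)=\int_{|x|\le r}\langle v\rangle h\,dx\,dv,\qquad \lambda_h=e^{2\lambda_0}\frac{m_h}r,\qquad \hat h=h+|F'|Eu^2\lambda_h,$$
$$\mathcal A(h)=\|h\|^2-\int_0^\infty e^{\mu_0-\lambda_0}(1+2r\mu_0')\lambda_h^2\,dr .$$
This is the quadratic form of the linear theory [14, 12, 11]. The perturbations that preserve all Casimirs to first order form the space
$$H_0=\Big\{h\in H:\ \int\chi(E,L)\,\hat h\,dz=0\ \text{ for all }\chi\in C^1(\mathbb R^2)\Big\}.$$
The static characteristic flow acts unitarily on $H$. Let $\mathcal T$, the derivative along this flow, be its skew-adjoint generator. The conditions of linear stability and linear instability are:

**(S)** $\mathcal A(h)>0$ for all $h\in H_0\setminus\{0\}$.

**(U)** $\mathcal A(h)<0$ for some $h$ with $\hat h\in\operatorname{Ran}\mathcal T$.

If each level set of $(E,L)$ in $\Omega$ is a single orbit in $(r,w,L)$, then $\{\hat h:h\in H_0\}=(\ker\mathcal T)^\perp=\overline{\operatorname{Ran}\mathcal T}$. In that case (S) and (U) cover everything except the marginal situation where $\mathcal A\geq0$ on $H_0$ with a null vector. We do not assume this property.

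### 1.4 Results

**Theorem 1 (stability).** Assume (A) and (S). For every $K>0$ there are $\delta_0,C>0$ with the following property. Let $\mathring f$ be admissible, with
$$\mathring f\le K,\qquad |v|+|x\times v|\le K\ \text{ on }\operatorname{supp}\mathring f,\tag{1.4}$$
and $\delta:=\|\mathring f-Q\|_{L^1}\le\delta_0$. Then the solution is global, the spacetime is timelike and null geodesically complete, $|v|\le C$ on $\operatorname{supp}f(t)$, and for all $t\in\mathbb R$
$$\|f(t)-Q\|_{L^1}+\|\lambda(t)-\lambda_0\|_\infty+\|\mu(t)-\mu_0\|_\infty\le C\sqrt\delta .$$

The bound $\mathring f\le K$ cannot be dropped. Adding a bump $\alpha^{-2}f_1(x/\alpha,v)$ costs only $O(\alpha)$ in $L^1$, but changes $\lambda$ by a fixed amount.

**Theorem 2 (instability).** Assume (A) and (U). There are $c>0$, admissible data $\mathring f_j$ supported in a fixed compact set with $\mathring f_j\to Q$ uniformly, and times $t_j>0$ in the intervals of existence, such that
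$$\|f_j(t_j)-Q\|_{L^1}\ge c,\qquad\|\lambda_j(t_j)-\lambda_0\|_\infty\ge c .$$

Next we verify (S) for the standard families
$$Q_\kappa=\Phi(1-E/E_0)\,L^l,\qquad l\ge0.$$
Here $\Phi$ is continuous, vanishes on $(-\infty,0]$, is $C^1$ with $\Phi'>0$ on $(0,\infty)$, and $\Phi(s)\sim cs^k$ as $s\downarrow0$ for some $c,k>0$. The parameter $\kappa=\log E_0-\mu_0(0)$ measures the central redshift.

Let $(0,\kappa_{\max})$ be the maximal interval on which these compactly supported equilibria exist. If $k<l+\frac32$, then $\kappa_{\max}=\infty$ [17]. Let $M(\kappa)$ be the mass, $N(\kappa)=\int Q_\kappa\,dz$ the rest mass, and $E_b=1-M/N$ the fractional binding energy.

**Theorem 3.**

(a) If $k<l+\frac32$, then $dM/d\kappa>0$ for small $\kappa$, and (S) holds for all $\kappa$ below the first critical point of $M$.

(b) If $\Phi(s)=s_+^k$ with $0<k<3l+\frac72$, then $\kappa_{\max}>0$ and $dE_b/d\kappa>0$ for small $\kappa$. Moreover (S) holds for all $\kappa<\kappa_{\max}$ below the first critical point of $E_b$.

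All these equilibria are therefore nonlinearly stable. Part (b) is Ipser's criterion [13], called the weak binding energy hypothesis in [19]. We obtain it for isotropic and anisotropic polytropes, at the nonlinear level.

For instability we use the following theorem of [11]; see also [19, §6]. Let $l=0$, and let $\Phi(s)=(e^s-1)_+$ (the King model) or $\Phi(s)=s_+^k$ with $1\le k<\frac32$. For all large $\kappa$ there is a spherically symmetric $\chi\in C^1(\mathbb R^6)$ whose associated dynamically accessible perturbation $h$ has $\mathcal A(h)<0$. In our notation this perturbation is given by $\hat h=F'\mathcal T\chi=\mathcal T(F'\chi)$. So (U) holds, and we obtain:

**Corollary 4.** The relativistic King model and the isotropic polytropes with $1\le k<\frac32$ are nonlinearly stable for small central redshift and nonlinearly unstable for large central redshift.

The method also gives global existence away from equilibria.

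**Theorem 5.** There are universal constants $c_*,C>0$ with the following property. Let $\mathring f$ be admissible and let $P_0=\max_{\operatorname{supp}\mathring f}\langle v\rangle$. If $M^2\|\mathring f\|_\infty P_0^4\le c_*$, then the solution is global and causally geodesically complete, and $\langle v\rangle\le CP_0$ on its support.

This condition is scale invariant and does not force dispersion. For any fixed $f_1\in C^1_c$ it holds for the data $\epsilon^{-1}f_1(x,v/\epsilon)$ of the Newtonian limit once $\epsilon$ is small. In that regime, [21] gives existence on bounded time intervals.

We make no claim about non-spherical perturbations, asymptotic stability, or the final state of unstable solutions.

### 1.5 Method

Suppose the momenta are bounded by $P$. Then the conservation laws keep $\rho$ close to $\rho_0$, with constants that depend on $P$. This closeness in turn bounds the momenta by a constant that is *independent of $P$ and of time*, which closes the argument.

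The first step follows the Newtonian theory. We use all Casimirs at fixed $L$, as in [15], together with the contradiction argument of Guo and Rein [9] and the convex duality of Guo and Lin [8]. The second step is Proposition 2.1. It starts from Andréasson's use of (1.3) to remove pointwise matter terms [1]. Its model is the momentum estimate for the spherical relativistic Vlasov–Poisson system [6].

## 2. A uniform momentum bound

Consider a causal geodesic of rest mass $\mathfrak m\in\{0,1\}$, parametrized by $t$. It solves the characteristic system of (1.1) with $\langle v\rangle$ replaced by $\Gamma=\sqrt{\mathfrak m^2+|v|^2}$. An affine parameter $s$ satisfies $dt/ds=e^{-\mu}\Gamma$.

**Proposition 2.1.** Suppose that on $[0,T)$ a solution satisfies
$$\frac{2m}r\le\theta<1,\qquad4\pi\int_0^\infty(1+r^2)\rho\,dr\le A.\tag{2.1}$$
Then there is $C_*=C_*(A,\theta)\geq1$ such that along every causal geodesic
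$$\Gamma(t)\le C_*\big(\Gamma(0)+\sqrt L\big),\qquad0\le t<T.$$
Put $c_0=(1-\theta)e^{-A/(1-\theta)}$. If $A\le c_0/6$, the term $\sqrt L$ can be omitted.

*Proof.* By continuous dependence on the initial point we may assume $L>0$. The geodesic then avoids the centre. From $(\mu+\lambda)'=4\pi re^{2\lambda}(\rho+p)$ we get $-A/(1-\theta)\le\mu+\lambda\le0$. Hence $e^{\mu-\lambda}\ge c_0$.

*Step 1: a boosted frame.* Define
$$B=-\int_r^\infty e^{\lambda-\mu}\lambda_t\,ds=\int_r^\infty4\pi se^{2\lambda}J\,ds,\qquad a=-\int_r^\infty e^{\mu+\lambda}\mathcal K\,ds .$$
By (1.3), $\partial_rB=e^{\lambda-\mu}\lambda_t$ and $\partial_tB=e^{\mu-\lambda}\mu'-a$.

We have $|J|\le\rho$, $|\mathcal K|\le8\pi\rho+2m/r^3$, and $\int_0^\infty2ms^{-3}ds=4\pi\int_0^\infty\rho\,ds$. Thus $|a|\le12\pi\int_0^\infty\rho\,ds$ and also $|a|\le3M/r^2$. Therefore
$$|B|\le B_0:=\frac A{1-\theta},\qquad|a|\le\frac{3A}{1+r^2}.$$

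Along the geodesic $\dot r=e^{\mu-\lambda}w/\Gamma$, so
$$e^{\mu-\lambda}\mu'+\lambda_tw/\Gamma=\dot B+a,$$
where $\dot B$ is the total derivative. With $q=e^{\mu-\lambda}L/(r^3\Gamma)>0$, the equations of motion become
$$\dot\Gamma=-(\dot B+a)w,\qquad\dot w=-(\dot B+a)\Gamma+q.$$
The positive quantities $Z_\pm=e^{\pm B}(\Gamma\pm w)$ therefore satisfy
$$\dot Z_\pm=\mp aZ_\pm\pm e^{\pm B}q.$$
Put $Z=Z_++e^{2B_0}Z_-$. Since $e^B\le e^{2B_0-B}$,
$$\dot Z\le|a|Z,\qquad2e^{-B_0}\Gamma\le Z\le2e^{3B_0}\Gamma.\tag{2.2}$$
The rapidity $\vartheta=\frac12\log(Z_+/Z_-)=B+\operatorname{artanh}(w/\Gamma)$ satisfies
$$\dot\vartheta=-a+\frac{e^{\mu-\lambda}}r\,\frac L{\mathfrak m^2r^2+L}.\tag{2.3}$$

*Step 2: a fast particle makes only one passage.* Let
$$c_1=\cosh(2B_0+1),\qquad\Lambda=2c_1\big(\Gamma(0)+12A\sqrt L/c_0\big),$$
and let $I$ be an interval on which $\Gamma\ge\Lambda$.

Consider a time in $I$ with $|\vartheta|\le B_0+1$. Then $\mathfrak m^2+L/r^2=\Gamma^2-w^2\ge\Gamma^2/c_1^2$. Since $\mathfrak m\le\Gamma(0)\le\Gamma/(2c_1)$, it follows that
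$$L/r^2\ge\mathfrak m^2,\qquad r\le2c_1\sqrt L/\Gamma\le c_0/(12A).$$
The second inequality gives $|a|\le c_0/(4r)$. If $A\le c_0/6$, this bound on $a$ holds for every $r$, and we can take $\Lambda=2c_1\Gamma(0)$ instead. In both cases (2.3) yields
$$\dot\vartheta\ge\frac{c_0}{4r}\ge|a|.$$

So $I$ splits into at most three consecutive intervals, on which $\vartheta<-B_0-1$, $|\vartheta|\le B_0+1$ and $\vartheta>B_0+1$ respectively. On the middle one, $\int|a|\,dt\le2(B_0+1)$. On each of the other two, $w$ has a fixed sign and $|\dot r|\ge c_0\tanh1\ge c_0/2$. Hence
$$\int_I|a|\,dt\le2(B_0+1)+\frac4{c_0}\int_0^\infty\frac{3A\,dr}{1+r^2}=:C_1 .$$

If $\Gamma(t)>\Lambda$, let $t_0<t$ be the last time at which $\Gamma=\Lambda$, and take $I=[t_0,t]$. Then (2.2) gives $\Gamma(t)\le e^{4B_0+C_1}\Lambda$. ∎

Suppose (2.1) holds on the whole interval of existence. Then the solution is global, by the continuation criterion and time reversal. Moreover $dt/ds\le\Gamma/c_0$ is bounded along each causal geodesic, so the spacetime is causally geodesically complete.

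**Proof of Theorem 5.** Take $A=\frac1{20}$ and $\theta=\frac12$, so that $A\le c_0/6$. Since $2m/r\le8\pi\int_0^rs\rho\,ds$, the second condition in (2.1) implies the first.

The scaling $f\mapsto\alpha^{-2}f(t/\alpha,x/\alpha,v)$ preserves the system and the hypothesis, and multiplies $M$ by $\alpha$. So we may assume $M=A/4$. At $t=0$, and as long as (2.1) holds, we have $\langle v\rangle\le C_*P_0$ on the support. Hence $\rho\le C\|\mathring f\|_\infty P_0^4\le C'c_*$, and
$$4\pi\int_0^\infty(1+r^2)\rho\,dr\le4\pi\|\rho\|_\infty+2M\le\tfrac34A$$
if $c_*$ is small. By continuity, (2.1) holds throughout. ∎

## 3. The mass near an equilibrium

In this section we assume only (A).

### 3.1 Preliminaries

Since $E\ge e_*:=e^{\mu_0(0)}$, we may redefine $F(s,L)=F(e_*,L)+e_*-s$ for all real $s\le e_*$. For each $y>0$ the equation $F(s,L)=y$ then has a unique solution $F^{-1}(y,L)\in[e_*-y,E_0]$.

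Fix $E_1\in(E_0,1)$. The set $\Sigma=\{E\le E_1\}$ is compact, say $\Sigma\subset\{r\le R_1\}$. Let $\omega\in L^1_{\rm loc}(\mathbb R)$ bound $|F'|$ for the values of $L$ that occur on $\Sigma$. Polar coordinates in $v$ give
$$\int\mathbf 1_\Sigma\,|\chi(E)|\,dv\le C\,\mathbf 1_{r\le R_1}\int_{e_*}^{E_1}|\chi(s)|\,ds.\tag{3.1}$$
In particular $\int|F'|\,dv\le C$.

Since $|F'|Eu^2=-w\,\partial_wQ$, integration by parts in $w$ gives
$$\int|F'|Eu^2\,\big(1,\ \langle v\rangle,\ \langle v\rangle u^2\big)dv=\int Q\,\big(1,\ \langle v\rangle(1+u^2),\ \langle v\rangle(3u^2-u^4)\big)dv.\tag{3.2}$$
The middle entry equals $\rho_0+p_0$. We also use $\psi'=4\pi r\psi e^{2\lambda_0}(\rho_0+p_0)$ and $\psi(\infty)=1$.

For $h\in H$ put $p_h=\int\langle v\rangle u^2h\,dv$, and define $\mu_h$ by
$$\mu_h'=e^{2\lambda_0}\big(4\pi rp_h+(1+2r\mu_0')m_h/r^2\big),\qquad\mu_h(\infty)=0.$$
By Cauchy–Schwarz, $\|\int|h|\,dv\|_{L^2(\mathbb R^3)}\le C\|h\|$. Hence $|m_h|\le C\|h\|\min(r^{3/2},1)$ and $|\lambda_h|+|\mu_h|\le C\|h\|$.

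**Lemma 3.1.**

(i) The map $h\mapsto\hat h$ is an isomorphism of $H$, and $\psi m_h(r)=\int_{|x|\le r}E\hat h\,dz$.

(ii) $\displaystyle\mathcal A(h)=\|\hat h\|^2-2\int E(1+u^2)\lambda_h\hat h\,dz-\int E(1-u^2)^2\lambda_h^2Q\,dz$.

(iii) The operator $S\hat h:=h+|F'|E\mu_h$ is self-adjoint, and $\langle S\hat h,\hat h\rangle=\mathcal A(h)$. The operator $S-I$ is compact, vanishes on functions odd in $w$, and takes values in the even functions.

*Proof.* (i) By (3.2), the $r$-derivative of the integral is $\psi m_h'+\psi'm_h$. This proves the formula, and injectivity follows. Given $\gamma\in H$, define $\tilde m$ by $\psi\tilde m=\int_{|x|\le r}E\gamma\,dz$ and put $h=\gamma-|F'|Eu^2e^{2\lambda_0}\tilde m/r$. The same computation gives $m_h=\tilde m$, so $\hat h=\gamma$.

(ii) By (3.2),
$$\|h\|^2=\|\hat h\|^2-2\int Eu^2\lambda_h\hat h\,dz+\int E(3u^2-u^4)\lambda_h^2Q\,dz.$$
By (i) and an integration by parts,
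$$2\int E\lambda_h\hat h\,dz=\int_0^\infty(re^{\mu_0-\lambda_0})'\lambda_h^2\,dr=\int_0^\infty e^{\mu_0-\lambda_0}(1+2r\mu_0')\lambda_h^2\,dr-\int E(1+u^2)\lambda_h^2Q\,dz.$$
These two identities give (ii).

(iii) For $h,k\in H$, part (i) gives
$$\langle S\hat h,\hat k\rangle=\langle h,k\rangle+\int_0^\infty\big(4\pi r\psi e^{2\lambda_0}p_hm_k+\mu_h(\psi m_k)'\big)dr.$$
After an integration by parts this equals
$$\mathcal A(h,k):=\langle h,k\rangle-\int_0^\infty Wm_hm_k\,dr,\qquad W=\psi e^{2\lambda_0}\frac{1+2r\mu_0'}{r^2},\tag{3.3}$$
which is the symmetric bilinear form of $\mathcal A$.

Next, $(S-I)\hat h=|F'|E(\mu_h-u^2\lambda_h)$ is even. If $h_j\rightharpoonup0$, then $\lambda_{h_j},\mu_{h_j}\to0$ pointwise and boundedly. This gives compactness. For odd $h$ we have $\lambda_h=\mu_h=0$ and $\hat h=h$. ∎

### 3.2 A distance to the equilibrium

Let $f\ge0$ be continuous and compactly supported, with $2m<r$. Put
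$$n=e^{2\lambda_0}\frac{m-m_0}r,\qquad g(r,w,L)=f\big(r,\sqrt{1-2n}\;w,L\big).$$
Note that $1-2n=e^{2(\lambda_0-\lambda)}$. The substitution turns $e^\lambda dx\,dv$ into $dz$. It also gives
$$\rho=\int\langle v\rangle\,b\,g\,dv,\qquad p=\int\langle v\rangle u^2\,\tilde b\,g\,dv,\tag{3.4}$$
where
$$b=\sqrt{(1-2n)(1-2nu^2)}=1-(1+u^2)n-\tfrac12(1-u^2)^2n^2+O(n^3),$$
$$\tilde b=(1-2n)^{3/2}(1-2nu^2)^{-1/2}=1-(3-u^2)n+O(n^2).$$
Differentiating $\psi(m-m_0)$ in $r$, we obtain the exact identity
$$\psi(m-m_0)(r)=\int_{|x|\le r}E\Big[b\,(g-Q)+\big(b-1+(1+u^2)n\big)Q\Big]dz.\tag{3.5}$$

Define
$$d=\int_Q^g\big(E-F^{-1}(y,L)\big)dy,\qquad D(f)=\int d\,dz.$$
The integrand in $d$ has the sign of $y-Q$, so $d\ge0$.

For continuous $\chi$, the Casimir
$$\mathcal C_\chi(f)=\int\!\!\int_0^g\chi\big(F^{-1}(y,L),L\big)\,dy\,dz$$
is conserved by the flow. Write $\mathcal C$ for the case $\chi(s,L)=s$. The following two quantities are then also conserved:
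$$\Delta(f)=|M-M_0|+\sup_{|\chi|\le1}|\mathcal C_\chi(f)-\mathcal C_\chi(Q)|,\qquad\mathcal E(f)=M-M_0-\mathcal C(f)+\mathcal C(Q).$$
From the definitions,
$$\mathcal E=D+\mathcal R,\qquad\text{where}\quad\mathcal R(f)=M-M_0-\int E(g-Q)\,dz.\tag{3.6}$$

For real $\tau$, the concave function $g\mapsto\tau(g-Q)-d$ attains its maximum over $g\ge0$ at $g=F(E-\tau,L)$. This gives Young's inequality
$$\tau(g-Q)\le d+Y_\tau,\qquad Y_\tau=\int_0^\tau\big(F(E-s,L)-F(E,L)\big)ds.\tag{3.7}$$
For $|\tau|\le\tau_0:=E_1-E_0$ we have
$$0\le Y_\tau\le|\tau|\,\mathbf 1_\Sigma\int_{E-|\tau|}^{E+|\tau|}\omega(s)\,ds.\tag{3.8}$$

Fix $\theta$ with $\theta_0:=\sup2m_0/r<\theta<1$. Let $\mathcal X_P$ be the set of continuous, compactly supported $f$ with
$$0\le f\le P,\qquad|v|\le P\ \text{ on }\operatorname{supp}f,\qquad2m/r\le\theta.$$
We take $P$ so large that $Q\in\mathcal X_P$. On $\mathcal X_P$ we have $1-\theta\le1-2n\le(1-\theta)^{-1}$. In the rest of this section, constants may depend on $P$.

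**Lemma 3.2.** For $f\in\mathcal X_P$,
$$D(f)+\Delta(f)\le C\|f-Q\|_{L^1}.\tag{3.9}$$
Suppose also that $\varepsilon:=\sqrt{D(f)}\le1$, and put $\varrho=\int|g-Q|\,dv$. Then $\varrho$, $\rho-\rho_0$ and $p-p_0$ are $O(\varepsilon)$ in $L^1\cap L^2(\mathbb R^3)$, and
$$|n|\le C\varepsilon\min(r^{1/2},r^{-1}),\qquad|\mathcal R|\le C\varepsilon\|n\|_\infty,\tag{3.10}$$
$$\|f-Q\|_{L^1}+\|\lambda-\lambda_0\|_\infty+\|\mu-\mu_0\|_\infty\le C\varepsilon.\tag{3.11}$$

*Proof.* Since $Q$ is monotone in $|w|$, for $c>0$ we have
$$\int|Q(r,cw,L)-Q(r,w,L)|\,dw=|c^{-1}-1|\int Q\,dw.$$
Therefore
$$\|g-Q\|_{L^1}\le C\|f-Q\|_{L^1}+C\int|n|Q\,dz,\tag{3.12}$$
and the same holds with $f$ and $g$ exchanged. As $|n|\le C\|f-Q\|_{L^1}/r$, we get $\|g-Q\|_{L^1}\le C\|f-Q\|_{L^1}$. The integrands of $D$ and $\mathcal C_\chi$ are uniformly Lipschitz in $g$, and (3.9) follows.

Apply (3.7) with $\tau\operatorname{sign}(g-Q)$ in place of $\tau$, and integrate in $v$. By (3.8) and (3.1),
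$$\tau\varrho\le\int d\,dv+C_1\tau^2\mathbf 1_{r\le R_1}\qquad(0\le\tau\le\tau_0).$$
Since $\varrho\le C$, we may take $\tau=\varrho/C_2$ with $C_2$ large. This gives $\varrho^2\le C\int d\,dv$. For $r>R_1$, the choice $\tau=\tau_0$ gives $\varrho\le C\int d\,dv$. Hence $\|\varrho\|_{L^1\cap L^2}\le C\varepsilon$.

By (3.4),
$$|\rho-\rho_0|+|p-p_0|\le C\varrho+C|n|\mathbf 1_{r\le R_1}.\tag{3.13}$$
Since $|n|\le C|m-m_0|/r$, Gronwall's lemma gives
$$|m-m_0|\le C\int_0^rs^2\varrho\,ds\le C\varepsilon\min(r^{3/2},1).$$
This proves the bounds on $n$, $\lambda-\lambda_0$, $\rho-\rho_0$ and $p-p_0$. The bound on $\mathcal R$ follows from (3.5) at $r=\infty$. The bound on $f-Q$ follows from (3.12) with $f$ and $g$ exchanged. Finally,
$$\mu'-\mu_0'=e^{2\lambda}\Big(\frac{m-m_0}{r^2}+4\pi r(p-p_0)\Big)+\frac{2n}{1-2n}\,\mu_0',\tag{3.14}$$
and the right side is $O(\varepsilon)$ in $L^1(dr)$. ∎

**Lemma 3.3.** Let $f_j\in\mathcal X_P$, $0<\varepsilon_j\to0$ and $D(f_j)\le\beta^2\varepsilon_j^2$. Then there is $h\in H$ such that, along a subsequence:

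1. $\gamma_j:=(g_j-Q)/\varepsilon_j\rightharpoonup\hat h$ in $L^1(dz)$, and $\|\hat h\|^2\le2\beta^2$;
2. $n_j/\varepsilon_j\to\lambda_h$ uniformly, and $(\mu_j-\mu_0)/\varepsilon_j\to\mu_h$ pointwise and boundedly on $r>0$;
3. $\mathcal R(f_j)/\varepsilon_j^2\to\frac12\big(\mathcal A(h)-\|\hat h\|^2\big)$.

*Proof.* For $a>0$ put
$$\omega_j^a=\mathbf 1_\Sigma\,(a\varepsilon_j)^{-1}\int_{|s-E|\le a\varepsilon_j}\omega(s)\,ds.$$
By (3.1), this sequence converges in $L^1(dz)$. For large $j$, (3.7) and (3.8) give
$$|\gamma_j|\le\frac{d_j}{a\varepsilon_j^2}+a\,\omega_j^a .$$
The first term has integral at most $\beta^2/a$, and $a$ is arbitrary. So $(\gamma_j)$ is uniformly integrable and tight. By the Dunford–Pettis theorem, a subsequence converges weakly to some $\gamma$.

Let $\phi$ be bounded, and put $a=\|\phi\|_\infty$. Then $\varepsilon_j^{-2}Y_{\varepsilon_j\phi}\to\frac12|F'|\phi^2$ almost everywhere, and this sequence is dominated by $a^2\omega_j^a$. So (3.7) with $\tau=\varepsilon_j\phi$ gives
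$$\int\phi\gamma\,dz\le\beta^2+\frac12\int|F'|\phi^2\,dz.$$
Taking $\phi$ supported outside $\Omega$ shows that $\gamma=0$ there. Taking truncations of $\gamma/|F'|$ shows that $\|\gamma\|^2\le2\beta^2$. By Lemma 3.1(i), $\gamma=\hat h$ for some $h\in H$.

By Lemma 3.2, the functions $n_j/\varepsilon_j$ are locally equicontinuous and uniformly small near $0$ and $\infty$. So a subsequence converges uniformly. Dividing (3.5) by $\varepsilon_j$ and using Lemma 3.1(i) identifies the limit as $\lambda_h$.

By (3.4) and (3.2),
$$\frac{p_j-p_0}{\varepsilon_j}\rightharpoonup\int\langle v\rangle u^2\big(\hat h-(3-u^2)\lambda_hQ\big)dv=p_h\quad\text{in }L^1(\mathbb R^3).$$
Integrating (3.14) from $r$ to $\infty$ now gives the convergence of $(\mu_j-\mu_0)/\varepsilon_j$.

Finally, (3.5) and the expansion of $b$ give
$$\mathcal R(f_j)=-\int E(1+u^2)n_j(g_j-Q)\,dz-\frac12\int E(1-u^2)^2n_j^2Q\,dz+O(\varepsilon_j^3).$$
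Assertion 3 follows from Lemma 3.1(ii). ∎

## 4. Proof of Theorem 1

The next lemma shows that matter cannot concentrate while $D$ is small. It does not use (S).

**Lemma 4.1.** Given $K$, there are $P$ and $\varepsilon_1,\delta_1\in(0,1]$ with the following property. Let $\mathring f$ be admissible, satisfy (1.4), and have $\|\mathring f-Q\|_{L^1}\le\delta_1$. Then $\mathring f\in\mathcal X_P$. If the solution exists on $[0,T]$ with $D(f(t))\le\varepsilon_1^2$, then $f(t)\in\mathcal X_P$ and (2.1) holds on $[0,T]$, with constants depending only on $Q$.

*Proof.* Put $A=1+4\pi\int(1+r^2)\rho_0\,dr$. Choose $P\ge2C_*(A,\theta)(1+K)$ with $Q\in\mathcal X_P$. Initially $|m-m_0|\le C\min(\delta_1,r^3)$, so $\mathring f\in\mathcal X_P$ if $\delta_1$ is small.

Let $f\in\mathcal X_P$ with $D(f)\le\varepsilon_1^2$. Then $|\rho-\rho_0|\le C_P$, and $\int r^2|\rho-\rho_0|\,dr\le C_P\varepsilon_1$ by Lemma 3.2. Splitting the integral at $r=\varepsilon_1^{1/3}$ gives
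$$\int_0^\infty(1+r^2)|\rho-\rho_0|\,dr\le C_P\,\varepsilon_1^{1/3}.$$
Using also (3.10), we fix $\varepsilon_1$ so small that every such $f$ satisfies (2.1) and $2m/r\le\frac12(\theta+\theta_0)$.

Suppose now that $f(s)\in\mathcal X_P$ for $0\le s\le t$, where $t\le T$. Proposition 2.1 gives $|v|\le C_*(1+K)\le P/2$ on the support. We also have $f\le K$ and $2m/r\le\frac12(\theta+\theta_0)$. Every condition defining $\mathcal X_P$ is thus strictly improved, and the lemma follows by continuity. ∎

**Proposition 4.2.** Assume (S). For each $P$ there are $\varepsilon_0,C>0$ such that $D(f)\le C\Delta(f)$ for all $f\in\mathcal X_P$ with $D(f)\le\varepsilon_0^2$.

*Proof.* Otherwise there are $f_j\in\mathcal X_P$ with $0<\varepsilon_j^2:=D(f_j)\to0$ and $\Delta(f_j)=o(\varepsilon_j^2)$. Let $h$ be given by Lemma 3.3 with $\beta=1$.

For $\chi\in C^1_c(\mathbb R^2)$, the definition of $d$ gives
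$$\Big|\int\chi(E,L)(g_j-Q)\,dz-\mathcal C_\chi(f_j)+\mathcal C_\chi(Q)\Big|\le\|\partial_1\chi\|_\infty\,D(f_j).$$
Dividing by $\varepsilon_j$ and passing to the limit, we find $h\in H_0$.

Since $F^{-1}$ is bounded for $0<y\le P$, we have $|\mathcal E(f_j)|\le C\Delta(f_j)=o(\varepsilon_j^2)$. Then (3.6) and Lemma 3.3 give
$$0=1+\tfrac12\big(\mathcal A(h)-\|\hat h\|^2\big).$$
This is impossible if $h=0$. If $h\ne0$, it gives $\mathcal A(h)=\|\hat h\|^2-2\le0$, which contradicts (S). ∎

**Proof of Theorem 1.** Take $P,\varepsilon_1,\delta_1$ from Lemma 4.1. We may assume $\varepsilon_1\le\varepsilon_0$ and $\delta_0\le\delta_1$. By (3.9), $D(\mathring f)+\Delta(\mathring f)\le C\delta$. As long as $D(f(t))\le\varepsilon_1^2$, Lemma 4.1 and Proposition 4.2 give
$$D(f(t))\le C\Delta(f(t))=C\Delta(\mathring f)\le C\delta.$$
For small $\delta_0$ the right side is less than $\varepsilon_1^2$. Since $D(f(t))$ is continuous in $t$, this bound and (2.1) hold on the whole forward interval of existence. Time reversal handles $t<0$. Section 2 gives global existence and completeness, and (3.11) gives the estimate. ∎

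## 5. Proof of Theorem 2

We work in the variables $(r,w,L)$. The formula
$$p_0=\frac{2\pi}{r^2}e^{-\mu_0}\int_0^\infty\!\!\int_0^\infty F(s,L)\big(e^{-2\mu_0}s^2-1-L/r^2\big)_+^{1/2}ds\,dL$$
shows that $p_0\in C^1$, and hence $\mu_0\in C^2$, for $r>0$. So the static flow is a $C^1$ flow on $\Omega$. It leaves invariant the dense subspace $|F'|\,C^1_c(\Omega)$ of $H$. This subspace is therefore a core for $\mathcal T$ [18, Theorem VIII.11].

### Step 1: a growing mode

Approximate the compact operator $S-I$ in norm by finite rank operators built from vectors in $\operatorname{Dom}\mathcal T$. This gives
$$\langle S\mathcal T\phi,\mathcal T\phi\rangle\ge\tfrac12\|\mathcal T\phi\|^2-C\|\phi\|^2.$$
The operator $\mathcal T$ reverses parity in $w$. So by (U) and Lemma 3.1(iii), the left side is negative for some odd $\phi$. It is also weakly lower semicontinuous on $\operatorname{Dom}\mathcal T$. Hence it attains a negative minimum $-z_0^2$, with $z_0>0$, among odd $\phi$ with $\|\phi\|\le1$.

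The minimizer satisfies $\mathcal TS\mathcal T\phi=z_0^2\phi$. Since $S\phi=\phi$, the nonzero vector $\gamma_u=z_0\phi-\mathcal T\phi$ satisfies
$$(z_0+\mathcal TS)\gamma_u=0.$$

### Step 2: two facts about the linearized equation

For $\operatorname{Re}z>0$,
$$z+\mathcal TS=(z+\mathcal T)\Big[I+\big(z(z+\mathcal T)^{-1}-I\big)(I-S)\Big].$$
The bracket is the identity plus a compact operator analytic in $z$. It tends to $I$ in norm as $z\to+\infty$. By the analytic Fredholm theorem [18, Theorem VI.14], $R(z)=(z+\mathcal TS)^{-1}$ is meromorphic on $\operatorname{Re}z>0$.

Let $\Pi$ be its residue at $z_0$. Then $\Pi\gamma_u=\gamma_u$, so $\Pi\ne0$. Fix $\eta\in(0,z_0)$ such that $R$ has no pole on the line $\operatorname{Re}z=\eta$.

A *weak solution* is a weakly continuous curve $\gamma(t)\in H$ that satisfies, in integrated form,
$$\frac d{dt}\langle\gamma,\phi\rangle=\langle S\gamma,\mathcal T\phi\rangle\qquad\text{for all }\phi\in\operatorname{Dom}\mathcal T.$$
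Let $\gamma$ be a weak solution with $\|\gamma(t)\|\le Ce^{\eta t}$. We claim:

**(L1)** If it is defined on $[0,\infty)$, then $\Pi\gamma(0)=0$.

**(L2)** If it is defined on $\mathbb R$, with this bound for all $t$, then $\gamma\equiv0$.

Indeed, $\int_0^\infty e^{-zt}\gamma\,dt$ is holomorphic for $\operatorname{Re}z>\eta$ and equals $R(z)\gamma(0)$ there. This proves (L1).

In the situation of (L2), we also have $-\int_{-\infty}^0e^{-zt}\gamma\,dt=R(z)\gamma(0)$ for $0<\operatorname{Re}z<\eta$. So for small $\sigma>0$, the Fourier transform of $e^{-\eta t-\sigma|t|}\gamma(t)$ is
$$\big(R(\eta+\sigma+i\xi)-R(\eta-\sigma+i\xi)\big)\gamma(0).$$
This tends to zero locally uniformly in $\xi$ as $\sigma\downarrow0$. The bounded function $e^{-\eta t}\gamma(t)$ therefore has zero Fourier transform, which proves (L2).

### Step 3: the data

By density and Lemma 3.1(i), there is a real $h^0\in C_c(\Omega)$ with $\Pi\hat h^0\ne0$. Let $\delta_j\downarrow0$ and consider $Q+\delta_jh^0$, which is nonnegative for large $j$. For this function $n=\delta_j\lambda_{h^0}$, and
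$$g=F\big(E\sqrt{1-2nu^2},L\big)+\delta_jh^0\big(r,\sqrt{1-2n}\,w,L\big).$$
Thus $(g-Q)/\delta_j\to\hat h^0$ locally uniformly in $\Omega$.

Since $|F'|\ge c>0$ near $\operatorname{supp}h^0$, we have $F(E+C\delta_j,L)\le g\le F(E-C\delta_j,L)$. Hence
$$d\le C\delta_j\big(F(E-C\delta_j,L)-F(E+C\delta_j,L)\big),$$
and $D\le C\delta_j^2$ by (3.1).

Let $\mathring f_j$ be a spherically symmetric mollification of $Q+\delta_jh^0$. We take it so fine that $\mathring f_j\to Q$ uniformly and $g$ changes by at most $\delta_j^2$ in $L^1$. For large $j$ these data are admissible and satisfy (1.4) with a fixed $K$. By (3.6) and (3.10),
$$D(\mathring f_j)+|\mathcal E(\mathring f_j)|\le C\delta_j^2.\tag{5.1}$$

### Step 4: the nonlinear equation

In the variables $(r,e^\lambda w)$ the characteristic system of (1.1) is Hamiltonian, with Hamiltonian $e^\mu\langle v\rangle$. In terms of $g$, this says
$$\partial_tg+\{g,E_f\}=0,\qquad E_f=e^{\mu-\mu_0}E\sqrt{1-2nu^2},$$
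where $\{a_1,a_2\}=e^{-\lambda_0}(\partial_ra_1\,\partial_wa_2-\partial_wa_1\,\partial_ra_2)$. In this notation $\mathcal T\chi=\{\chi,E\}$.

For $\chi\in C^1_c(\Omega)$, integration by parts gives
$$\frac d{dt}\int\chi(g-Q)\,dz=\int\mathcal T\chi\,\big(g-Q+|F'|(E_f-E)\big)dz+\int\{\chi,E_f-E\}(g-Q)\,dz.\tag{5.2}$$
Suppose $f\in\mathcal X_P$ and $D\le1$. On $\operatorname{supp}\chi$, Lemma 3.2, (3.13) and (3.14) give
$$|E_f-E|\le C\sqrt D,\qquad|\nabla_{r,w}(E_f-E)|\le C(\sqrt D+\varrho).$$
So the first term on the right of (5.2) is $O(\sqrt D)$. The second is $O(D)$, because $\|\varrho\|_{L^2}^2\le CD$.

### Step 5: $D$ does not stay small

Suppose, for a contradiction, that $\sup_tD(f_j(t))\to0$, where the supremum is over the forward interval of existence. By Lemma 4.1, for large $j$ the solution exists for all $t\ge0$ and stays in $\mathcal X_P$. Put
$$N_j=\sup_{t\ge0}e^{-\eta t}\sqrt{D(f_j(t))}.$$
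After passing to a subsequence, one of two cases holds.

*Case 1: $N_j/\delta_j$ is bounded.* Put $s_j=0$ and $\varepsilon_j=\delta_j$, and let $t$ range over $[0,\infty)$.

*Case 2: $N_j/\delta_j\to\infty$.* Let $s_j$ be a time at which the supremum is attained, and put $\varepsilon_j=\sqrt{D(f_j(s_j))}\ge N_j$. We may assume $s_j\to s_\infty\in[0,\infty]$. Redefine $f_j(t)=\mathring f_j$ for $t<0$, and let $t$ range over $\mathbb R$.

In both cases $\varepsilon_j\to0$, and for each fixed $t$ and large $j$,
$$D(f_j(s_j+t))\le C\varepsilon_j^2e^{2\eta t}.$$

Put $\gamma_j(t)=(g_j(s_j+t)-Q)/\varepsilon_j$. By (5.2), the functions $t\mapsto\int\chi\gamma_j(t)\,dz$ are locally Lipschitz, uniformly in $j$. Pass to a subsequence along which they converge for countably many $\chi$, chosen so that the $|F'|\chi$ are dense in $H$. This determines the limit in Lemma 3.3 uniquely. So the conclusions of that lemma hold for every $t$ along one subsequence. The limit $\gamma(t)=\widehat{h(t)}$ is weakly continuous and satisfies $\|\gamma(t)\|\le Ce^{\eta t}$.

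By Lemma 3.3, $(E_{f_j}-E)/\varepsilon_j\to E(\mu_h-u^2\lambda_h)$. Divide (5.2) by $\varepsilon_j$, integrate in time and use dominated convergence. This gives
$$\frac d{dt}\int\chi\gamma\,dz=\int\mathcal T\chi\;S\gamma\,dz .$$
In Case 2 the equation also holds across and before $t=-s_\infty$, because $\gamma(t)=0$ for $t<-s_\infty$ by (5.1). Since $|F'|\,C^1_c(\Omega)$ is a core, $\gamma$ is a weak solution.

In Case 1, $\gamma(0)=\hat h^0$. This contradicts (L1).

In Case 2, $\mathcal E(f_j)=O(\delta_j^2)=o(\varepsilon_j^2)$, so (3.6) gives $\mathcal R(f_j(s_j))/\varepsilon_j^2\to-1$. By Lemma 3.3, $\gamma(0)\ne0$. This contradicts (L2).

### Step 6: conclusion

There is thus $\varepsilon_2\in(0,\varepsilon_1]$ such that, along a subsequence, $D(f_j(t))$ reaches $\varepsilon_2^2$. Let $t_j$ be the first such time. By Lemma 4.1, $f_j(t_j)\in\mathcal X_P$. So (3.9) gives $\|f_j(t_j)-Q\|_{L^1}\ge c$. By (3.6), (3.10) and (5.1),
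$$\varepsilon_2^2\le C\delta_j^2+C\varepsilon_2\|n_j(t_j)\|_\infty.$$
Hence $\|\lambda_j(t_j)-\lambda_0\|_\infty\ge c$ for large $j$. ∎

## 6. Proof of Theorem 3

Assumption (A) holds for these families, because $\Phi'$ is locally integrable. In this section a dot denotes $d/d\kappa$, and $\nu=k+l+\frac32$.

### 6.1 The family and its Jacobi field

Put $y=\log E_0-\mu_0$, so that $Q_\kappa=\Phi(1-e^{-y}\langle v\rangle)L^l$. Then
$$\rho_0=r^{2l}G(y),\qquad p_0=r^{2l}\tilde G(y),\qquad\int Q_\kappa\,dv=r^{2l}\mathcal N(y),$$
where, for a constant $c_l>0$,
$$(G,\tilde G,\mathcal N)(y)=c_l\int_1^\infty\Phi(1-e^{-y}s)\,(s^2-1)^{l+1/2}\Big(s^2,\ \frac{s^2-1}{2l+3},\ s\Big)ds .$$
Take $1-e^{-y}s$ as the variable of integration. One then sees that these functions are $C^1$ and vanish for $y\le0$, and that $G\sim cy^\nu$ and $G'\sim c\nu y^{\nu-1}$ as $y\downarrow0$. Also $G'>0$ for $y>0$, and $\tilde G'=G+\tilde G$ by (3.2).

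The equilibrium solves
$$m_0'=4\pi r^{2+2l}G(y),\qquad y'=-\frac{m_0+4\pi r^{3+2l}\tilde G(y)}{r(r-2m_0)},\qquad m_0(0)=0,\quad y(0)=\kappa.\tag{6.1}$$
Its radius $R$ is the zero of $y$. Near $r=0$, the integral form of (6.1) is a contraction for $y$ in the supremum norm. Away from $0$ it is a regular ODE. So the solution is $C^1$ in the initial value. The solution and this derivative depend continuously on $G,\tilde G\in C^1_{\rm loc}$.

Put $\xi=\dot m_0$ and $\zeta=\psi\dot y$. Differentiating (6.1) gives
$$\xi'=V\zeta,\qquad\zeta'=-W\xi,\qquad\xi(0)=0<\zeta(0).$$
Here $W>0$ is defined in (3.3), and $V=4\pi r^{2+2l}G'(y)/\psi$. We have $V>0$ on $(0,R)$. On $[R,\infty)$ we have $V=0$ and $\xi=\dot M$.

Let $\Theta(r)$ be the continuous polar angle of the vector $(\zeta,\xi)$, with $\Theta(0)=0$. Then
$$\Theta'=V\cos^2\Theta+W\sin^2\Theta\ge0,$$
with strict inequality on $(0,R)$. The exterior metric is Schwarzschild, so $(\zeta,\xi)$ extends to $r=\infty$, jointly continuously in $(r,\kappa)$. It is nonzero there, since $\zeta$ is a nonzero constant on $[R,\infty)$ if $\dot M=0$.

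Thus $\Theta_\infty(\kappa)=\Theta(\infty)$ is positive and continuous, and $\dot M$ has the sign of $\sin\Theta_\infty$. Since $\xi$ is constant on $[R,\infty]$, the angle $\Theta$ reaches no new multiple of $\pi$ there.

### 6.2 A Sturm argument

Define
$$\delta M(h)=\int E\hat h\,dz=m_h(R),\qquad\delta N(h)=\int\hat h\,dz=\int(h+\lambda_hQ)\,dz.$$
Both vanish on $H_0$. Put $h_1=|F'|E\dot y$, which is $\dot Q_\kappa$. Then $m_{h_1}=\xi$, $\delta M(h_1)=\dot M$ and $\delta N(h_1)=\dot N$. By (3.3),
$$\mathcal A(h_1,h)=\int_0^\infty(\zeta m_h)'\,dr=\zeta(\infty)\,\delta M(h).\tag{6.2}$$

**Lemma 6.1.** Suppose that $m_h$ vanishes at $R$ and at every zero of $\xi$ in $(0,R)$. Then $\mathcal A(h)\ge0$. If equality holds, then $h$ is a constant multiple of $h_1$ on each nodal interval of $\xi$.

*Proof.* Cauchy–Schwarz in $v$ gives $\|h\|^2\ge\int_0^R(m_h')^2V^{-1}dr$, with equality only if $h/(|F'|E)$ depends on $r$ alone. Where $\xi\ne0$ we have Picone's identity
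$$\frac{(m_h')^2}V-Wm_h^2=\Big(\frac{\zeta m_h^2}\xi\Big)'+\frac1V\Big(m_h'-\frac{\xi'}\xi m_h\Big)^2.$$

Let $r_0$ be an endpoint of a nodal interval, so that $m_h(r_0)=0$. We claim that $\zeta m_h^2/\xi\to0$ at $r_0$. This is clear if $\xi(r_0)\ne0$. Otherwise $|\xi(r)|\ge c|\int_{r_0}^rV|$ near $r_0$, while $m_h(r)^2=o(|\int_{r_0}^rV|)$ by Cauchy–Schwarz.

Since $m_h=0$ for $r\ge R$, the lemma follows by integrating over the nodal intervals. ∎

If $\Theta_\infty<\pi$, then $\xi>0$ on $(0,R]$, and $h_1\notin H_0$ because $\dot M>0$. Lemma 6.1 therefore gives
$$\Theta_\infty<\pi\ \Longrightarrow\ \text{(S)}.\tag{6.3}$$

### 6.3 Small redshift

Define $\ell$ by $4\pi\ell^{2+2l}G(\kappa)=\kappa$, and write $y(\ell r)=\kappa\bar y(r)$ and $m_0(\ell r)=\kappa\ell\,\bar m(r)$. Then
$$\bar m'=r^{2+2l}\frac{G(\kappa\bar y)}{G(\kappa)},\qquad\bar y'=-\frac{\bar m+r^{3+2l}\tilde G(\kappa\bar y)/G(\kappa)}{r(r-2\kappa\bar m)},\qquad\bar y(0)=1.$$
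As $\kappa\to0$, the two quotients by $G(\kappa)$ converge in $C^1_{\rm loc}$ to $\bar y_+^\nu$ and $0$. The limit problem is the Emden–Fowler equation
$$(r^2U')'=-r^{2+2l}U_+^\nu,\qquad U(0)=1,$$
with mass function $\mathsf m=-r^2U'$.

In both parts of the theorem $\nu<5+4l$, so $U$ has a zero [4]. In particular $\kappa_{\max}>0$. Fix a radius $r_*$ beyond this zero.

The pair $(\dot y,\dot m_0/\ell)(\ell r)$ is the derivative of $(\bar y,\bar m)$ with respect to the initial value $\bar y(0)$. By the scaling of the limit problem, it converges uniformly on $[0,r_*]$ to the nowhere vanishing pair
$$\big(U+\sigma rU',\ (1-\sigma)\mathsf m+\sigma r\mathsf m'\big),\qquad\sigma=\frac{\nu-1}{2+2l}>0.\tag{6.4}$$

**Proof of (a).** If $k<l+\frac32$, then $\sigma<1$, and the second component of (6.4) is positive on $(0,r_*]$. Hence $\Theta_\infty\in(0,\pi)$ for small $\kappa$. By continuity this persists until $\dot M$ first vanishes. Now apply (6.3). ∎

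For (b) we need two facts about small $\kappa$.

*First, $\Theta_\infty<2\pi$.* Where $U>0$, put
$$X=-\frac{rU'}U,\qquad\mathcal P=r^3(U')^2+r^2UU'+\frac2{\nu+1}r^{3+2l}U^{\nu+1}.$$
Direct differentiation gives
$$\mathcal P'=\Big(\frac{6+4l}{\nu+1}-1\Big)r^{2+2l}U^{\nu+1}>0,\qquad r^2U^2X'=\mathcal P+\frac{\nu-1}{\nu+1}r^{3+2l}U^{\nu+1}>0.$$
So $U+\sigma rU'=U(1-\sigma X)$ has exactly one zero where $U>0$. It is negative where $U\le0$. The angle of (6.4) is nondecreasing, so at $r_*$ it lies in $(\pi/2,3\pi/2)$. The claim follows.

*Second, $\dot E_b>0$.* For $\Phi(s)=s_+^k$, substitute $s=1+(e^y-1)\tau$ in the integrals of §6.1. This shows that $G/y^\nu$, $\mathcal N/y^\nu$ and $\tilde G/y^{\nu+1}$ extend smoothly to $y=0$, and that
$$1-\frac{\mathcal N}G=\frac{l+3/2}{\nu+1}\,y+O(y^2).$$
The rescaled system is therefore $C^1$ in $\kappa$ up to $\kappa=0$. Since
$$N-M=4\pi\int_0^\infty r^{2+2l}\big(e^{\lambda_0}\mathcal N(y)-G(y)\big)dr,$$
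the same is true of $E_b/\kappa$. Its value at $\kappa=0$ is
$$\frac1{\mathsf m(\infty)}\int_0^\infty r^{2+2l}U_+^\nu\Big(-rU'-\frac{l+3/2}{\nu+1}U\Big)dr=\frac{l+3/2}{(\nu+1)\,\mathsf m(\infty)}\int_0^\infty r^{2+2l}U_+^{\nu+1}dr>0.$$
The claim follows.

### 6.4 Proof of (b)

Polytropes have a second family of deformations, the scaling $\alpha^{-2}Q(x/\alpha,v)$. Its derivative at $\alpha=1$ is
$$h_2=|F'|\big(Er\mu_0'-c_2(E_0-E)\big),\qquad c_2=\frac{2+2l}k,$$
where we used $kQ=|F'|(E_0-E)$. The scaling sends $m_0(r)$ to $\alpha m_0(r/\alpha)$ and $N$ to $\alpha N$. Hence
$$m_{h_2}=m_0-rm_0',\qquad\delta M(h_2)=M,\qquad\delta N(h_2)=N.$$

Differentiate $r\mu_0'=e^{2\lambda_0}(m_0/r+4\pi r^2p_0)$, using $(r^2p_0)'=(2+2l)rp_0-r^2(\rho_0+p_0)\mu_0'$. The result is
$$(\psi r\mu_0')'+Wm_{h_2}=(2+2l)\,4\pi r\psi e^{2\lambda_0}p_0 .$$
Inserting this in (3.3) gives
$$\begin{aligned}\mathcal A(h_2,h)&=-c_2\int(E_0-E)h\,dz-(2+2l)\int_0^\infty4\pi r\psi e^{2\lambda_0}p_0\,m_h\,dr\\&=-c_2\int(E_0-E)\hat h\,dz=c_2\big(\delta M(h)-E_0\,\delta N(h)\big).\end{aligned}\tag{6.5}$$

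Now let $\kappa$ lie below the first critical point of $E_b$. Then
$$M\dot N-\dot MN=N^2\dot E_b>0.$$
By (6.2), (6.5) and the symmetry of $\mathcal A$,
$$\zeta(\infty)M=c_2(\dot M-E_0\dot N).$$
So whenever $\dot M=0$, we have $\dot N>0$ and $\zeta(\infty)<0$. Thus $\Theta_\infty$ never equals $2\pi$ in this range of $\kappa$. By §6.3 and continuity, $\Theta_\infty\in(0,2\pi)$. There are three cases.

*Case $\Theta_\infty<\pi$.* Apply (6.3).

*Case $\Theta_\infty=\pi$.* Here $\xi>0$ on $(0,R)$, and $h_1\notin H_0$ because $\delta N(h_1)=\dot N>0$. Lemma 6.1 gives (S).

*Case $\pi<\Theta_\infty<2\pi$.* Here $\dot M<0$, and $\xi$ has exactly one zero $r_1$ in $(0,R]$, with $r_1<R$. Put $h_*=Mh_1-\dot Mh_2$. Then $\delta M(h_*)=0$ and $\delta N(h_*)=N^2\dot E_b>0$. By (6.2) and (6.5),
$$\mathcal A(h_*,h)=c_2E_0\dot M\,\delta N(h)\qquad\text{whenever }\delta M(h)=0.$$
In particular $\mathcal A(h_*)<0$. So $m_{h_*}(r_1)\ne0$, by Lemma 6.1.

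Let $h\in H_0$. Then $\mathcal A(h_*,h)=0$. Choose $s\in\mathbb R$ with $m_{h+sh_*}(r_1)=0$. Lemma 6.1 gives
$$0\le\mathcal A(h+sh_*)=\mathcal A(h)+s^2\mathcal A(h_*),$$
so $\mathcal A(h)\ge0$.

Suppose $\mathcal A(h)=0$. Then $s=0$. Since $\xi(R)\ne0$, the equality case of Lemma 6.1 gives $h=\alpha\,h_1\mathbf 1_{r<r_1}$ for some constant $\alpha$. As in (6.2),
$$0=\mathcal A(h,h_*)=\alpha\,\zeta(r_1)\,m_{h_*}(r_1).$$
The last two factors are nonzero, so $h=0$. This proves (S) and completes the proof of Theorem 3. ∎

## References

1. H. Andréasson, *Regularity results for the spherically symmetric Einstein–Vlasov system*, Ann. Henri Poincaré 11 (2010); arXiv:1006.2248.
2. H. Andréasson, M. Kunze, *Static solutions to the spherically symmetric Einstein–Vlasov system: a particle-number-Casimir approach*, arXiv:2202.01835.
3. H. Andréasson, M. Kunze, G. Rein, *Global existence for the spherically symmetric Einstein–Vlasov system with outgoing matter*, Comm. Partial Differential Equations 33 (2008).
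4. J. Batt, W. Faltenbacher, E. Horst, *Stationary spherically symmetric models in stellar dynamics*, Arch. Ration. Mech. Anal. 93 (1986).
5. S. Eo, *Nonlinear phase mixing in Einstein–Vlasov system near Schwarzschild spacetime*, arXiv:2609.13394.
6. R. Glassey, J. Schaeffer, *On symmetric solutions of the relativistic Vlasov–Poisson system*, Comm. Math. Phys. 101 (1985).
7. S. Günther, G. Rein, C. Straub, *A Birman–Schwinger principle in general relativity: linearly stable shells of collisionless matter surrounding a black hole*, arXiv:2204.10620.
8. Y. Guo, Z. Lin, *Unstable and stable galaxy models*, Comm. Math. Phys. 279 (2008).
9. Y. Guo, G. Rein, *A non-variational approach to nonlinear stability in stellar dynamics applied to the King model*, Comm. Math. Phys. 271 (2007).
10. M. Hadžić, Z. Lin, *Turning point principle for relativistic stars*, Comm. Math. Phys. 387 (2021).
11. M. Hadžić, Z. Lin, G. Rein, *Stability and instability of self-gravitating relativistic matter distributions*, Arch. Ration. Mech. Anal. 241 (2021); arXiv:1810.00809.
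12. M. Hadžić, G. Rein, *Stability for the spherically symmetric Einstein–Vlasov system: a coercivity estimate*, arXiv:1205.6198; *On the small redshift limit of steady states of the spherically symmetric Einstein–Vlasov system and their stability*, arXiv:1407.4649.
13. J. R. Ipser, *A binding-energy criterion for the dynamical stability of spherical stellar systems in general relativity*, Astrophys. J. 238 (1980).
14. J. R. Ipser, K. S. Thorne, *Relativistic, spherically symmetric star clusters I*, Astrophys. J. 154 (1968).
15. M. Lemou, F. Méhats, P. Raphaël, *A new variational approach to the stability of gravitational systems*, Comm. Math. Phys. 302 (2011).
16. M. Lemou, F. Méhats, P. Raphaël, *Orbital stability of spherical galactic models*, Invent. Math. 187 (2012).
17. T. Ramming, G. Rein, *Spherically symmetric equilibria for self-gravitating kinetic or fluid models in the non-relativistic and relativistic case: a simple proof for finite extension*, SIAM J. Math. Anal. 45 (2013).
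18. M. Reed, B. Simon, *Methods of Modern Mathematical Physics I*, Academic Press, 1980.
19. G. Rein, *Stability and instability results for equilibria of a (relativistic) self-gravitating collisionless gas: a review*, Class. Quantum Grav. 40 (2023), 193001.
20. G. Rein, A. D. Rendall, *Global existence of solutions of the spherically symmetric Vlasov–Einstein system with small initial data*, Comm. Math. Phys. 150 (1992); erratum 176 (1996).
21. G. Rein, A. D. Rendall, *The Newtonian limit of the spherically symmetric Vlasov–Einstein system*, Comm. Math. Phys. 150 (1992).
22. Ya. B. Zel'dovich, M. A. Podurets, *The evolution of a system of gravitationally interacting point masses*, Soviet Astron. 9 (1966).
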